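\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\exc}{\mathrm{exc}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\step}[2]{\vspace{6pt}\noindent{\bf Step #1.} {\em #2}\vspace{3pt}}

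\begin{document}
\title{The multiple cover formula for $K3$ orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oberdieck and Pandharipande derived the multiple cover formula for $K3$ surfaces from a conjectural GW/PT correspondence for relative 3-folds. We prove an unconditional multiple cover formula for all $K3$ orbifolds, that is, for $K3$ surfaces with arbitrary ADE singularities. The formula holds in every genus and curve class, and for all descendents, including those of twisted sectors. A $k$-fold cover is weighted by an explicit root of unity. When $k$ is odd and prime to the orders of the stabilizers, the weight can be traded for a signed Adams operation on the twisted sectors. For nonsingular surfaces, the result is the original conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A {\em $K3$ orbifold} is the nonsingular Deligne-Mumford stack $\CX$ associated to a projective surface $X$ with rational double points whose minimal resolution
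\[ \pi: Y\to X \]
is a $K3$ surface. Near a singular point $p$, the stack is modelled on $[\BC^2/G_p]$ for a finite group $G_p\subset \mathrm{SL}_2(\BC)$. Examples are $K3$ surfaces, their quotients by finite symplectic groups, and the Kummer orbifolds $[A/\pm1]$. Apart from abelian surfaces, the $K3$ orbifolds are the only projective orbifold surfaces with trivial canonical bundle.

The Chen-Ruan cohomology $H^*_{\CR}(\CX)$ is the sum of $H^*(X,\BC)$ and of one line, of complex degree $1$, for each nontrivial conjugacy class of each $G_p$. Divisibility of curve classes will refer to the lattice $\pi_*H_2(Y,\BZ)$. Let $\beta\neq 0$ be an effective class in this lattice. The symplectic form defines a surjective cosection \cite{KL} on the moduli space of twisted stable maps \cite{AGV}, and hence a reduced virtual class. For homogeneous $\gamma_i\in H^*_{\CR}(\CX)$, the {\em reduced descendent invariants} are
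\[
\big\langle \tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)\big\rangle^{\CX}_{g,\beta}
=\int_{[\Mbar_{g,n}(\CX,\beta)]^{\red}}\prod_{i=1}^n \ev_i^*(\gamma_i)\,\psi_i^{a_i}\,,
\]
where the $\psi_i$ are the cotangent classes of the coarse curve.

For nonsingular $X$, the invariants in primitive classes are computed in \cite{BL,MPT}. Oberdieck and Pandharipande \cite{ObP} conjectured a formula which reduces all other classes to primitive ones. The main result of their recent paper \cite[Theorem 2]{OP} derives the conjecture from a GW/PT correspondence for families of relative 3-folds, which is assumed there. The unconditional cases in the literature include the Katz-Klemm-Vafa formula \cite{PT}, classes of divisibility $2$ \cite{BB}, and Hodge integrals with point insertions \cite[Theorem 3]{OP}. Blomme and Carocci \cite{BC} have proven the analogous conjecture for abelian surfaces. We know of no earlier formulation for orbifolds.

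Let $0\neq\alpha\in H_2(Y,\BZ)$ satisfy $\alpha^2\geq -2$. Choose a $K3$ surface $S$ and an isomorphism of graded algebras $\varphi:H^*(Y,\BQ)\to H^*(S,\BQ)$ which preserves the point class and takes $\alpha$ to a primitive effective class. The {\em primitive invariants} of $\alpha$ are
\[
\sP_{g,\alpha}\Big(\prod_i\tau_{a_i}(\gamma_i)\Big)=\Big\langle\prod_i\tau_{a_i}(\varphi(\gamma_i))\Big\rangle^S_{g,\varphi(\alpha)}\,.
\]
They do not depend on the choices. We set $\sP_{g,\alpha}=0$ if $\alpha^2<-2$, and we write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$. In Section \ref{local}, we give explicit formulas for a rational combination $\xi$ of the exceptional curves of $\pi$ and for a graded isometry
\[ L: H^*_{\CR}(\CX)\to H^*(Y,\BC) \]
extending $\pi^*$. Both are assembled from local data which depend only on the groups $G_p$.

\begin{thm}[Multiple Cover Formula]\label{main}
For every $K3$ orbifold $\CX$, every effective class $\beta\neq0$, and every genus $g$,
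\[
\Big\langle \prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{\CX}_{g,\beta}
=\sum_{k|\beta}k^{2g-3+\sum_i\deg_{\BC}(\gamma_i)}
\sum_{\substack{\alpha\in H_2(Y,\BZ)\\ \pi_*\alpha=\beta/k}}
\ee(k\,\xi\cdot\alpha)\;\sP_{g,\alpha}\Big(\prod_{i=1}^n\tau_{a_i}(L\gamma_i)\Big)\,.
\]
\end{thm}

The inner sum is finite because the exceptional lattice is negative definite. If $X$ is nonsingular, then $\xi=0$ and $L$ is the identity, and we obtain the $K3$ case of \cite[Theorem 2]{OP} with the hypothesis removed.

At good primes, the formula can be written in terms of orbifolds alone. Let $N$ be twice the least common multiple of the orders $|G_p|$. For $k$ prime to $N$, let $\Psi_k$ be the automorphism of $H^*_{\CR}(\CX)$ which fixes $H^*(X)$ and acts on the twisted sectors by
\[ \Psi_k(1_h)=(-1)^{\lfloor k\theta\rfloor}\,1_{h^k}\,,\qquad h\in G_p \text{ with eigenvalues } \ee(\pm\theta)\,,\quad 0<\theta<1\,. \]
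Since $k$ is odd, the sign is unchanged by $\theta\mapsto 1-\theta$.

A {\em primitive model} of $(\CX,\beta/k)$ consists of a $K3$ orbifold $\CX_k$ with resolution $Y_k$, an identification of the local models of $\CX$ and $\CX_k$, and an isomorphism $\varphi_k:H^*(Y,\BQ)\to H^*(Y_k,\BQ)$ of graded algebras. We require $\varphi_k$ to match the point classes and the exceptional curves, and to map the integral lifts of $\beta/k$ onto the integral lifts of a primitive effective class $\beta_k$ of $\CX_k$. We also write $\varphi_k$ for the induced map on Chen-Ruan cohomology.

\begin{thm}\label{adams}
Suppose that every $k|\beta$ is prime to $N$, and choose a primitive model for each $k$. Then
\[
\Big\langle \prod_{i=1}^n\tau_{a_i}(\gamma_i)\Big\rangle^{\CX}_{g,\beta}
=\sum_{k|\beta}k^{2g-3+\sum_i\deg_{\BC}(\gamma_i)}
\Big\langle \prod_{i=1}^n\tau_{a_i}(\varphi_k\Psi_k^{-1}\gamma_i)\Big\rangle^{\CX_k}_{g,\beta_k}\,.
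\]
\end{thm}

The restriction on $k$ cannot be dropped, as the example of Section \ref{example} shows.

The proof has two independent parts. Section \ref{smooth} treats nonsingular surfaces. We follow the strategy of \cite{OP} and use the stable pairs calculations made there. In place of the relative correspondence, we apply Pardon's absolute correspondence \cite{Par} to a family of open Calabi-Yau 3-folds obtained from $S\times\p^1$ by iterated blow-ups.

Section \ref{points} analyzes the orbifold points. The outcome, Proposition \ref{resolve}, is a form of the crepant resolution conjecture \cite{BGr} for reduced invariants, and the pair $(\xi,L)$ is a version of the change of variables predicted in \cite{BGr,BGh}. For the equivariant theory of $[\BC^2/G]$, results on that conjecture can be found in \cite{CCIT,Zhou} for type $A$, in \cite{Hu,BM} for type $D$, and in \cite{LP} for the cohomology ring. We do not use them. Rose \cite{Rose} assumed the genus $0$ statement for Kummer orbifolds in order to count hyperelliptic curves.

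\section{Multiple cover formulas}

\subsection{The local data}\label{local}
Let $V=\BC^2$, and let $G\subset\mathrm{SL}(V)$ be a nontrivial finite group. We index symbols $1_h$ by elements $h\neq1$, with pairing $(1_h,1_{h^{-1}})=1/|G|$. The twisted sector of a conjugacy class is the sum of the symbols of its elements. At a marking of type $h$, a map has the form $(z^\theta f_1(z),z^{1-\theta}f_2(z))$ in coordinates where $h=\mathrm{diag}(\ee(\theta),\ee(-\theta))$ and $0<\theta<1$. We will resolve $[V/G]$ by moves of two kinds.

\vspace{5pt}
\noindent$\bullet$ {\em The cyclic move.} Let $G$ be generated by $h=\mathrm{diag}(\ee(1/m),\ee(-1/m))$. We replace $[V/G]$ by the minimal resolution. The exceptional curves form a chain $E_1,\ldots,E_{m-1}$, with $E_1$ meeting the proper transform of the first axis. Set
\begin{equation}\label{cyc}
\xi=\sum_{i=1}^{m-1}\frac{i(m-i)}{2m}E_i\,,\qquad
L(1_{h^j})=\sum_{i=1}^{m-1}\frac{1-\ee(ij/m)}{2m\sqrt{-1}\,\sin(\pi j/m)}E_i\quad(0<j<m)\,.
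\end{equation}
Define linear forms $\ell_1,\ldots,\ell_m$ on the span of the curves by $\ell_i\cdot E_j=\delta_{i,j}-\delta_{i,j+1}$. The intersection form is $-\sum_i\ell_i\otimes\ell_i$, and
\begin{equation}\label{cycl}
\ee(\xi\cdot\ell_i)=-\ee\Big(\frac{1-2i}{2m}\Big)\,,\qquad
L(1_{h^j})\cdot\ell_i=-\frac1m\,\ee\Big(\frac{j(2i-1)}{2m}\Big)\,.
\end{equation}
In particular, $L$ is an isometry.

\vspace{5pt}
\noindent$\bullet$ {\em The central move.} If $G$ is not cyclic, then $-1\in G$. Let $\bar G=G/\pm1$. We replace $[V/G]$ by $[T^*\p(V)/\bar G]$. Let $E$ be the zero section, so that $E^2=-2/|\bar G|$. The new twisted symbols $1_{\bar h,l}$ are indexed by an element $\bar h\neq1$ and a fixed point $l\in\p(V)$. An element $h\neq\pm1$ has eigenlines $l_\pm$ with eigenvalues $\ee(\pm\theta)$, where $0<\theta<\frac12$. Set
\begin{equation}\label{cen}
\xi=\frac E4\,,\qquad L(1_{-1})=\frac{E}{2\sqrt{-1}}\,,\qquad
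L(1_h)=\frac12\Big(\ee(-\theta/2)\,1_{\bar h,l_+}+\ee(\theta/2)\,1_{\bar h,l_-}\Big)\,.
\end{equation}
The assignment $h\mapsto(\bar h,l_+)$ is a bijection, and a direct check shows that $L$ is an isometry onto the span of $E$ and the new twisted sectors.

\vspace{5pt}
After a central move, the new stabilizers are cyclic. We therefore pass from $\CX$ to $Y$ by central moves followed by cyclic moves. The global class $\xi$ is the sum of the pullbacks of the local classes, and the global map $L$ is the composition of the local maps.

\subsection{Galois action}
The numbers $\ee(\xi\cdot\alpha)$ and the coefficients of $L$ lie in $\BQ(\ee(1/N))$. For $k$ prime to $N$, let $\sigma_k$ be the automorphism $\ee(1/N)\mapsto\ee(k/N)$.

\begin{lemma}\label{galois}
We have $\sigma_k(L)=L\circ\Psi_k$.
\end{lemma}
\begin{proof}
For cyclic groups, the claim is read off from \eqref{cycl}, and the case $m=2$ also covers the element $-1$ of a noncyclic group. Let $h\neq\pm1$ be as in \eqref{cen}, and write $k\theta=b+\eta$ with $b\in\BZ$ and $0<\eta<1$. The element $\bar h$ has eigenvalues $\ee(\pm2\theta)$ at both fixed points. The cyclic moves therefore replace $\bar h$ by $\bar h^k$ and contribute the sign $(-1)^{\lfloor2\eta\rfloor}$. The coefficients $\ee(\mp\theta/2)$ become $(-1)^b\ee(\mp\eta/2)$. If $\eta<\frac12$, we obtain $(-1)^bL(1_{h^k})$. If $\eta>\frac12$, then $h^k$ has angle $1-\eta$ and the eigenlines exchange roles. The identity $-\ee(\mp\eta/2)=\ee(\pm(1-\eta)/2)$ gives the same result.
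\end{proof}

\subsection{An example}\label{example}
Let $X$ be a general double plane branched along a sextic with one node, and let $H$ be the pullback of a line. The lifts of $H$ are $H+jE$ for $j\in\BZ$, with weights $(-1)^j$. The primitive genus $0$ invariants for $\alpha^2=0,2,6,8$ are $24$, $324$, $25650$, $176256$ by \cite{BL}. Hence
\[ \langle\,\rangle^{\CX}_{0,H}=324-2\cdot24=276\,, \]
which is the number of bitangents of the sextic given by the Pl\"ucker formulas. In class $2H$, Theorem \ref{main} yields
\[ \langle\,\rangle^{\CX}_{0,2H}=(176256-2\cdot25650+2\cdot24)+\frac{324+2\cdot24}{8}=125004+\frac{372}{8}\,. \]
The first summand is the invariant of a primitive model of $2H$. The formula of Theorem \ref{adams} would have $276$ in place of $372$, so it fails at $k=2$.

\section{Nonsingular surfaces}\label{smooth}

\subsection{Overview}
Section \ref{smooth} is devoted to Theorem \ref{main} in the absence of orbifold points.

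\begin{prop}\label{K3}
For a $K3$ surface $S$ and an effective class $\beta\neq0$,
\[ \Big\langle\prod_i\tau_{a_i}(\gamma_i)\Big\rangle^S_{g,\beta}=\sum_{k|\beta}k^{2g-3+\sum_i\deg_\BC(\gamma_i)}\,\sP_{g,\beta/k}\Big(\prod_i\tau_{a_i}(\gamma_i)\Big)\,. \]
\end{prop}

Let $\BC^*$ act on $\p^1$ with tangent weight $t$ at $0$. Gromov-Witten series of 3-folds count possibly disconnected curves without contracted connected components. They are weighted by $u^{2g-2}$, with an extra factor $u$ for each relative marking. Stable pairs are weighted by $q^\chi$. The variables are related by $-q=\exp(\sqrt{-1}\,u)$. As in \cite{MNOP}, the Nakajima basis identifies the spaces of relative conditions of degree $n$ in the two theories with
\[ \mathcal F_n=\bigoplus_{|\mu|=n}H^*(S^{\ell(\mu)})^{\mathrm{Aut}(\mu)}\cong H^*(S^{[n]})\,. \]

We will use two known cases of the GW/PT correspondence.
\begin{enumerate}
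\item[(i)] Consider a family of complex 3-folds, not necessarily proper, with trivial canonical bundles. For every compactly supported cohomology class on the relative space of $1$-cycles, the stable pairs series is rational in $q$ and equals the Gromov-Witten series \cite[Theorem 1.7]{Par}. As in \cite[Section 7]{OP}, we apply the result to analytic families.
\item[(ii)] The fully equivariant relative correspondence holds for the capped vertices and capped edges of toric 3-folds \cite{MOOP}. See \cite{MPT,PP,MR} for the stable pairs version. The poles in $q$ lie at $0$ and at roots of unity.
\end{enumerate}

\subsection{Caps}
Let $\CS\to T$ be a smooth quasi-projective family of surfaces over a nonsingular variety, with fiber powers $\CS^r$. For a fiber $S$, blow up a point of $S_\infty\subset S\times\p^1$, then a point of the proper transform of $S_\infty$, and so on, $r$ times in all. Finally, remove the proper transform $S'_\infty$. The choices are parameterized by Kleiman's space of iterated blow-ups \cite{Kl}, which is smooth over $T$ and has a proper birational map
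\[ (x_1,\ldots,x_r):B_r\to\CS^r\,. \]
Let $W_r\to B_r$ be the resulting family of open 3-folds. Before $S'_\infty$ is removed, the canonical class is $K_S-2S'_\infty$. Hence, {\em the canonical bundles of the fibers of $W_r$ are pulled back from the surface}, however the centers collide.

We denote curve classes on $W_r$ by $(\beta,\nu)$. Here $\beta$ is the image in the surface, and $\nu_i$ is the degree on the total transform of the $i$th exceptional divisor. The degree over $\p^1$ is $n=\sum_i\nu_i$. We always take $\nu_i>0$.

The centers are $\BC^*$-fixed, so $\BC^*$ acts on $W_r$. The points which do not flow to $S'_\infty$ form a closed subset of the blow-up. This subset consists of $S_0$ and of points lying over the $x_i$, and it contains every invariant complete curve of $W_r$. The $\BC^*$-fixed loci used below are therefore proper over the base, and invariants are defined by residues.

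Let $\mu$ be a partition of $n$ weighted by $H^*(\CS)$. For $\star\in\{\GW,\PT\}$, consider the theory of $W_r$ relative to $S_0$ in class $(0,\nu)$ with relative condition $\mu$. Pushing forward to $\CS^r$ defines a series $\sC^\star(\mu)$ with coefficients in $H^*(\CS^r)[t^{\pm1}]$.

\step{A}{The series $\sC^{\PT}(\mu)$ is rational in $q$, and $u^n\,\sC^{\PT}(\mu)=(-\sqrt{-1})^{\ell(\mu)-n}\,\sC^{\GW}(\mu)$.}

\begin{proof}
Given $r$ sections $x_1,\ldots,x_r$ of $\CS\to T$, we can pull back the series to $T$. We will prove the claim for all families with sections. The case of the tautological sections over $\CS^r$ is the statement itself. Both series commute with base change. Both are multiplicative when $\CS$ is a disjoint union, with $\mu$ distributed over the pieces, so the claim for the pieces implies the claim for the union.

The claim holds $\mathrm{GL}_2$-equivariantly for $\CS=\BC^2$. Indeed, the maximal torus has isolated fixed points on $B_r$, and the fibers of $W_r$ over them are toric. As $S_0=\BC^2$ contains no complete curves, capped localization \cite[Section 2]{MOOP} expresses the relative theory of each such fiber through capped vertices and capped edges, and (ii) applies. Consequently, the claim holds when $\CS$ is a rank $2$ vector bundle and all sections are zero.

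We now argue by induction on $r$, and then on an integer $m$ such that at most $m$ of the sections (including $x_1$) coincide with $x_1$ at any point of $T$. The cases $r=0$ and $m=0$ are trivial. The bubbling used in the induction is in the spirit of Nesterov's wall-crossing \cite{Nes}.

By base change, we may take $T$ to be the open subset of $\CS^r$ on which the bound $m$ holds. The locus $\Delta\subset T$ where exactly $m$ sections coincide with $x_1$ is then a disjoint union of nonsingular diagonals. Let
\[ M=\mathrm{Spec}_T\,\CO_T[v,I_\Delta/v] \]
be the deformation to the normal bundle of $\Delta$, with its $\mathbb G_m$-action. The fixed locus is $\Delta$. The complement of $\Delta\times\BA^1$ in $M$ is a $\mathbb G_m$-torsor over $\mathrm{Bl}_\Delta T$. Blow up $\CS\times_TM$ along the restriction of $x_1$ to $v=0$, and let $\CS'$ be the open subset on which the projection to $M$ is smooth. All $r$ sections lift to the equivariant family $\CS'\to M$. We pull back the weights of $\mu$ from $\CS$.

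Over $\mathrm{Bl}_\Delta T$, fewer than $m$ sections coincide with $x_1$, since the differences of the coordinates of the colliding sections generate $I_\Delta$. The claim holds there by induction on $m$. Over $\Delta$, the family $\CS'$ is the disjoint union of a rank $2$ vector bundle with $m$ zero sections and of a family with $r-m$ sections. The claim holds there equivariantly, by the previous case and induction on $r$. Finally,
\[ H^*_{\mathbb G_m}(M)\to H^*(\mathrm{Bl}_\Delta T)\oplus H^*_{\mathbb G_m}(\Delta) \]
is injective. A class in the kernel is pushed forward from $\Delta\times\BA^1$, and the equivariant Euler class of the normal bundle of $\Delta\times\BA^1$ is not a zero divisor. So the claim holds on $M$, and we restrict to $v=1$.
\end{proof}

\subsection{Localization}
Let $S$ now be a $K3$ surface. The {\em unexpanded} fixed loci of a relative theory are those for which the target has no bubbles. They define two objects.
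\begin{enumerate}
\item[$\bullet$] The linear form $\sV^\star_\beta$ on $\mathcal F_n$ is the contribution of the unexpanded fixed loci to the reduced theory of $(S\times\p^1,S_\infty)$ in class $(\beta,n)$. Stable pairs are weighted here by $q^{\chi-n}$.
\item[$\bullet$] The vector $\sU^\star(\nu,\gamma)\in\mathcal F_n$ is the contribution of the unexpanded fixed loci to the theory of $(W_r,S_0)$ in class $(0,\nu)$, integrated over $B_r$ against $\gamma\in H^*(S^r)$.
\end{enumerate}
We use the pairing of the degeneration formula to view the latter as a vector.

\step{B}{The series $\sV^{\PT}_\beta(\sU^{\PT}(\nu,\gamma))$ is rational in $q$ and equals $\sV^{\GW}_\beta(\sU^{\GW}(\nu,\gamma))$.}

\begin{proof}
Let $\CS$ be a twistor deformation of $S$ over a small disc. No nonzero effective class of $S$ deforms to first order, and the virtual classes of the family are the reduced classes of $S$, see \cite{MP2,PT}. Form the family $W_r$ for $\CS$. Its fibers have trivial canonical bundle.

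In class $(\beta,\nu)$, the $\BC^*$-fixed locus of the cycle space is compact. By the localization theorem, $t^a\gamma$ lifts for large $a$ to an equivariant class supported in a compact neighborhood of that locus. We apply (i) to the lift, over finite-dimensional approximations of $B\BC^*$. Hence, the $\BC^*$-residues of the two theories of $W_r$ with insertion $\gamma$ satisfy the correspondence.

Over $S\times\BC^*$, a fixed map is a union of covers of fibers, and a fixed stable pair is pulled back from $S^{[n]}$. Cut along these fibers. Each fixed locus becomes a fiber product, over $S^{\ell(\mu)}$ or $S^{[n]}$, of the unexpanded loci which define $\sV^\star_\beta$ and $\sU^\star$. The virtual tangent complex is the sum of the complexes of the two pieces minus that of the trivial tube. The residue is therefore $\sV^\star_\beta(\sU^\star)$.
\end{proof}

\step{C}{The vectors $\sU^{\GW}(\nu,\gamma)$ with $|\nu|=n$ span $\mathcal F_n$ over $\BC(t)((u))$.}

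\begin{proof}
Every relative marking maps to one of the points $x_i$. The $\mu$-component of $\sU^{\GW}(\nu,-)$ is therefore a correspondence from $S^r$ to $S^{\ell(\mu)}$ supported on the graphs of the maps
\[ (x_1,\ldots,x_r)\mapsto(x_{i_1},\ldots,x_{i_{\ell(\mu)}})\,. \]
Such a correspondence does not raise homological degree. Its degree-preserving part is a linear combination of the graphs, with coefficients that can be computed where the $x_i$ are distinct.

There, the curves are covers, of total degrees $\nu_i$, of $r$ disjoint lines with normal bundle $\CO(-1)^{\oplus2}$. So $\mu$ refines $\nu$. For $\mu=\nu$, the lowest term in $u$ comes from the genus $0$ Galois covers of the lines. It is nonzero, since the obstruction weights are $\pm jt/\nu_i$ for $0<j<\nu_i$. The claim follows by induction on the homological degree, and then on $\nu$ ordered by refinement.
\end{proof}

\subsection{Proof of Proposition \ref{K3}}
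We call a series {\em balanced} if it is invariant under $(u,t)\mapsto(ku,kt)$. We need three facts from \cite{OP}.

\vspace{5pt}
\noindent$\bullet$ Connected invariants of $S$ in class $0$, with arbitrary tautological insertions, vanish unless
\begin{equation}\label{zero} 2g-2+\sum_i\deg_\BC(\gamma_i)=0\,, \end{equation}
see \cite[Lemmas 5 and 11]{OP}. They are computed from the ring $H^*(S)$ and the point class.

\vspace{5pt}
\noindent$\bullet$ The stable pairs theory of the rubber over $S$ in class $(0,n)$ with $\chi>n$ vanishes, because of the cosection \cite[Section 5.6]{OP}.

\vspace{5pt}
\noindent$\bullet$ Let $\varphi_k$ be an isomorphism chosen for $\beta/k$ as in the definition of $\sP_{g,\beta/k}$. Then
\begin{equation}\label{ptmcf}
\sV^{\PT}_\beta(q,t)=\sum_{k|\beta}\sV^{\PT}_{\varphi_k(\beta/k)}\big(-(-q)^k,\,kt\big)\circ\varphi_k\,.
\end{equation}
Indeed, by \cite[Theorem 35]{OP}, the coefficient of $q^m$ on the left is a sum over $k|(\beta,m)$. The $k$th term is $(-1)^{(k-1)m/k}$ times a tautological integral over a Quot scheme of class $(\beta/k,m/k)$, in which $t$ enters only through $kt$. These integrals are invariant under $\varphi_k$ by \cite[Theorem 22]{OP}.

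\vspace{5pt}
By relative localization \cite{GV}, the series $\sC^\star$ is obtained from $\sU^\star$ by applying an operator of the form $1+(\text{rubber integrals in class }0)$. For stable pairs, the operator is the identity. For Gromov-Witten theory, a rubber term of genus $g$ with $\ell$ relative markings has degree $2g-2+\ell>0$ in $u$ and degree $\sum_i\deg_\BC(\gamma_i)-\ell$ in $t$. So the operator is invertible, and it is balanced by \eqref{zero}. Step A therefore reads
\[ \sU^{\PT}(\nu,\gamma)=u^{-n}\,\sA\,\sU^{\GW}(\nu,\gamma)\,, \]
where $\sA$ is an invertible balanced operator which commutes with the $\varphi_k$.

By Step C, the vectors $\sU^{\PT}$ also span. They are rational in $q$, so Step B shows that $\sV^{\PT}_\beta$ is rational in $q$ and that
\[ u^n\,\sV^{\GW}_\beta=\sV^{\PT}_\beta\circ\sA\,. \]
The substitution $q\mapsto-(-q)^k$ corresponds to $u\mapsto ku$. From \eqref{ptmcf}, we conclude
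\begin{equation}\label{gwmcf}
(u^n\sV^{\GW}_\beta)(u,t)=\sum_{k|\beta}(u^n\sV^{\GW}_{\varphi_k(\beta/k)})(ku,kt)\circ\varphi_k\,.
\end{equation}

In $u^n\sV^{\GW}_\beta$, exactly one connected component has nonzero class on $S$. The other components contribute balanced factors by \eqref{zero}. By induction on $n$, the identity \eqref{gwmcf} also holds for the connected series. Consider the relative condition $((\lambda_1,\gamma_1),\ldots,(\lambda_\ell,\gamma_\ell))$. Up to a nonzero factor depending only on the $\lambda_i$, the genus $g$ term of the connected series is
\[
u^{2g-2+\ell+n}\;t^{\sum_i\deg_\BC(\gamma_i)-n-\ell-1}\int_{[\Mbar_{g,\ell}(S,\beta)]^{\red}}c(\mathbb E^\vee)\prod_{i=1}^{\ell}\frac{\ev_i^*(\gamma_i)}{1-\lambda_i\psi_i}\,,
\]
see \cite[Section 6.4]{OP}. The total degree in $u$ and $t$ is $2g-3+\sum_i\deg_\BC(\gamma_i)$. The integral therefore satisfies the multiple cover formula for all positive integers $\lambda_i$. We finish as in \cite[Section 6.5]{OP}: the integral is a polynomial in the $\lambda_i$, and its coefficients of degree $g+\ell-\sum_i\deg_\BC(\gamma_i)$ are the descendent invariants. \qed

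\section{Orbifold points}\label{points}

\subsection{Overview}
Fix one of the moves of Section \ref{local}. Let
\[ P=[\p(V\oplus\BC)/G]\,,\qquad D=[\p(V)/G]\subset P\,, \]
and let $\widetilde P$ be the result of the move at the origin of $P$. We will compare the relative theories of $(P,D)$ and $(\widetilde P,D)$, using ordinary virtual classes. Unless stated otherwise, domains are connected.

The pair $(\widetilde P,D)$ deforms to a pair $(\widehat P,D)$ with $D$ ample.
\begin{enumerate}
\item[$\bullet$] For the cyclic move, simultaneous resolution gives
\[ \widehat P=\Big\{xy=\prod_{i=1}^m(w-c_is^2)\Big\}\subset\p(m,m,2,1)\,,\qquad D=\{s=0\}\,, \]
with distinct constants $c_i$. The line $\{y=0,\,w=c_is^2\}$ specializes to the proper transform of the first axis plus $E_1+\cdots+E_{i-1}$. It pairs with the exceptional classes as $\ell_i$. The line $\{x=0,\,w=c_is^2\}$ pairs as $-\ell_i$.
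\item[$\bullet$] For $m=2$, this surface is the square root stack of $\p(V)\times\p(V)$ along the diagonal. The class $E$ has degree $1$ on the fibers of the first projection and degree $-1$ on the fibers of the second. The deformation is $\mathrm{SL}(V)$-equivariant, and its quotient by $\bar G$ gives $\widehat P$ for the central move.
\end{enumerate}

The {\em degree} of a curve class is its intersection number $d\in\BQ$ with $D$. Invariants of $\widehat P$ in degree $d$ will always mean the sum over all classes $\alpha$ of degree $d$ with weights $\ee(\xi\cdot\alpha)$. The sum is finite since $D$ is ample. The weights are multiplicative, so the usual splitting identities remain valid. Both $P$ and $\widehat P$ have first Chern class $3D$.

Let $\iota$ be the inclusion of the inertia stack of $D$, and let $I$ be the image of $\iota_*$. The Chen-Ruan cohomologies decompose as
\[ H=\BC1\oplus I\oplus H_{\exc}\,,\qquad \widehat H=\BC1\oplus I\oplus\widehat H_{\exc}\,. \]
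The last summands are the orthogonal complements of $\BC1\oplus I$. They are pure of degree $1$, and they are the source and target of $L$. In particular, $\dim H=\dim\widehat H$.

We will use the degeneration formula of \cite{AF} for the deformation to the normal cone of $D$. The new component is a $\p^1$-bundle $Z\to D$. It is glued along one section, and $D$ specializes to the opposite section $D_0$.

\subsection{Discs}
Contact orders with $D$ are positive rational numbers. At a contact point of order $e$, the monodromy in $G$ has eigenvalues $\ee(\pm e)$. A {\em disc} is a genus $0$ relative map with a single contact point, of order $e\leq\frac12$. Its monodromy is nontrivial and determines $e$.

Suppose a disc has an expanded target. The normal bundle of $D$ is positive, so every connected component of the part in the bubbles reaches the relative divisor. Hence, that part is connected. Since the domain is a tree, the remaining components are again discs. If there is just one of them and all interior markings lie on it, then it has the same monodromy and order as the whole curve, and the bubbles are unstable. So that case does not occur.

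\begin{lemma}\label{disc}
All relative invariants of $(P,D)$ and $(\widehat P,D)$ of positive degree without interior markings vanish.
\end{lemma}
\begin{proof}
Let the contact orders be $e_1,\ldots,e_b$. The logarithmic tangent bundle has first Chern class $2D$, and its age at the $j$th contact point is the fractional part of $2e_j$. The virtual dimension is therefore $g-1+b+\sum_j\lfloor2e_j\rfloor$. The $j$th point evaluates to a curve if $2e_j\in\BZ$, and to a point otherwise. The virtual dimension exceeds the dimension of the evaluation space by
\[ g-1+\sum_j\lceil2e_j\rceil\,. \]
So only discs can contribute. A genus $0$ curve with one marking has trivial monodromy in any finite group. Hence, $P$ has no unmarked discs. For the same reason, the unmarked discs of the central move lift to the cyclic move with $m=2$.

Consider the cyclic move. The order is $j/m$ with $j\leq m/2$. By symmetry, we may suppose that the contact point is $[1:0:0:0]$. For $j=m/2$, this is imposed as a point condition. We localize for the torus which scales $x$ and $y$ with weights $\lambda$ and $-\lambda$. The invariant curves outside $D$ are the $2m$ lines and the conics $w=cs^2$, and the conics meet $D$ twice. The components of a fixed disc outside the bubbles are therefore Galois covers of the lines. There is at least one, again by monodromy, and the localization weights do not depend on $i$.

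Give the class $\alpha$ the weight $\ee(\eta\cdot\alpha)$ for a variable $\eta\in\widehat H_\exc$, and let $z_i=\ee(\eta\cdot\ell_i)$. By the remarks preceding the lemma, the count of discs has the form
\begin{equation}\label{power}
c\,\sum_{i=1}^mz_i^j+\Big(\text{products of at least two power sums }\sum_iz_i^{\pm j'}\text{ with }0<j'<j\Big)\,.
\end{equation}
The constant $c$ is the contribution of a single $j$-fold cover. Its deformation weights are $a\lambda/j$ for $2\leq a\leq j$. Its obstruction weights, including the point condition if $j=m/2$, are $-a\lambda/j$ for $1\leq a\leq j-1$. So $(-1)^{j-1}c>0$.

At $\eta=\xi$, the $z_i$ are the $m$th roots of $(-1)^{m-1}$ by \eqref{cycl}. All the power sums in \eqref{power} vanish.
\end{proof}

Degenerate to the normal cone of $D$, and specialize insertions from $I$ to $D_0$. By Lemma \ref{disc}, only curves contained in $Z$ contribute. We conclude:
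\begin{equation}\label{agree}
\text{\em the invariants }\big\langle\tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)\big\rangle_{g,d}\text{ \em of $P$ and $\widehat P$ agree if $n\geq1$ and all $\gamma_i\in I$.}
\end{equation}

\subsection{Absolute invariants}
We will show that the invariants \eqref{agree} determine all others. A similar phenomenon occurs for the stationary theory of $\p^1$ in \cite{NS}.

For fixed genus and homogeneous insertions, the degree is determined by the dimension constraint. We may therefore sum over all degrees, which we indicate by omitting $d$. Define operators $v_k$ on $H$ by
\[ v_0(\gamma)=\gamma\,,\qquad (v_{k+1}(\gamma),\phi)=\sum_{d>0}\langle\tau_k(\gamma)\,\tau_0(\phi)\rangle_{0,d}\,, \]
and define $\widehat v_k$ on $\widehat H$ in the same way. The following identities are standard \cite{KM,Giv,Ts}.
\begin{enumerate}
\item[(a)] The pairing $(v_k(\gamma),v_l(\gamma'))$ equals $\langle\tau_k(\gamma)\tau_{l-1}(\gamma')\rangle_0+\langle\tau_{k-1}(\gamma)\tau_l(\gamma')\rangle_0$ for $(k,l)\neq(0,0)$, where $\tau_{-1}=0$.
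\item[(b)] The degree $d$ part of $D*v_k(\gamma)-v_k(D\cup\gamma)$ is $d$ times the degree $d$ part of $v_{k+1}(\gamma)$. Here $*$ is the small quantum product.
\item[(c)] If $2g-2+n>0$, each descendent $\tau_k(\gamma)$ can be replaced by the ancestor insertion $\sum_{j=0}^kv_{k-j}(\gamma)\bar\psi^j$, where $\bar\psi$ is pulled back from $\Mbar_{g,n}$.
\end{enumerate}

\begin{lemma}\label{span}
For every $M\geq1$, the elements $\sum_{j=0}^kv_{k-j}(\gamma)z^j$ with $\gamma\in I$ and $k\geq0$ span $H[z]/(z^M)$.
\end{lemma}
\begin{proof}
The space $H$ is the sum of blocks $H_h=H^*(\p(V\oplus\BC)^h)$ of dimension $3$, one for each conjugacy class of $G$. A genus $0$ curve with two markings has inverse monodromies at the markings, so $D*$ preserves the blocks. On each block, $D*$ permutes a basis cyclically, with nonzero coefficients. The calculation is the same as for weighted projective spaces \cite{CCLT}:
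\begin{enumerate}
\item[$\bullet$] For $h=1$, the basis is $1,D,D^2$.
\item[$\bullet$] Let $h$ have eigenvalues $\ee(\pm\theta)$ with $0<\theta<\frac12$. The three fixed points have ages $3\theta$, $1$, $2-3\theta$. The curve degree between two of them is determined modulo $\BZ$ by the eigenvalues. The dimension constraint then leaves only the cycle through the points in this order, with curve degrees $\theta$, $\theta$, $1-2\theta$. In each case, there is a unique map, an unobstructed cover of the line joining the points.
\item[$\bullet$] For $h=-1$, the cycle consists of the fundamental class of the fixed line, the origin, and the point class of the line. One step is the cup product, and the other two count a single cover of degree $\frac12$.
\end{enumerate}
Let $\gamma\in I\cap H_h$ be the class of a fixed point on $D$. Then $D\cup\gamma=0$. By (b), $v_k(\gamma)$ is a nonzero multiple of the $k$th basis vector of the cycle. Moreover, $\|v_{k+1}(\gamma)\|/\|v_k(\gamma)\|\to0$, since the curve degrees tend to infinity.

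Suppose $\sum_{j=0}^{b}\phi_j(v_{k-j}(\gamma))=0$ for all large $k$, where the $\phi_j$ are linear forms on $H_h$ and $\phi_b\neq0$. Let $k$ tend to infinity in a residue class modulo $3$ for which $\phi_b(v_{k-b}(\gamma))\neq0$. That term dominates the others, a contradiction. So no nonzero linear form on $H_h[z]/(z^M)$ annihilates the given elements.
\end{proof}

\step{D}{There is an isometry $L':H\to\widehat H$, equal to the identity on $\BC1\oplus I$, which identifies all descendent invariants of $P$ and $\widehat P$ in positive degree.}

\begin{proof}
By (a) and \eqref{agree}, the families $v_k(\gamma)$ and $\widehat v_k(\gamma)$ with $\gamma\in I$ have the same Gram matrix. The first family spans $H$ by Lemma \ref{span}, and $\dim H=\dim\widehat H$. Hence, there is a unique isometry $L'$ with
\[ L'v_k(\gamma)=\widehat v_k(\gamma)\qquad\text{for all }\gamma\in I,\ k\geq0\,. \]
It is the identity on $I$.

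Let $2g-2+n>0$ and $n\geq1$. The ancestor invariants are multilinear forms on $H[z]/(z^{3g-2+n})$. By (c) and \eqref{agree}, the map $L'$ identifies them on the spanning set of Lemma \ref{span}, and hence identifies them everywhere. The case $(g,n)=(0,3)$ shows that $L'$ is an isomorphism of quantum rings. So $L'(1)=1$, and $L'$ maps $H_\exc$ to $\widehat H_\exc$. In particular, $L'$ is graded and commutes with $D\,\cup$, and the identification holds for each degree $d$ separately.

By (b) and induction on $k$, we now have $L'v_k=\widehat v_kL'$ on all of $H$. Then (c) identifies the descendent invariants for the above $(g,n)$. The remaining cases follow from the divisor equation for $D$.
\end{proof}

\subsection{Relative invariants}
We pass from absolute to relative invariants by the triangular method of \cite{MP1}, developed for orbifolds in \cite{CDH}.

\begin{lemma}\label{fiber}
Write a contact order as $e=\theta+j$ with $0<\theta\leq1$ and $j\in\BZ_{\geq0}$. Let $\delta$ and $\delta'$ be classes on inverse sectors of $D$ compatible with $e$. The genus $0$ fiber class invariant
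\[ \big\langle\tau_k(\iota_*\delta)\,\big|\,(e,\delta')\big\rangle^Z_0 \]
vanishes for $k<j$. For $k=j$, it is a positive multiple of the pairing of $\delta$ and $\delta'$.
\end{lemma}
\begin{proof}
Consider the moduli space of such maps with the interior marking on $D_0$. It has no obstructions over the stack of expanded curves: the pullback of $T_D$ has degree $0$ on a two-pointed genus $0$ curve, and the vertical logarithmic tangent bundle is $\CO(D_0)$. So the virtual class is the fundamental class, of relative dimension $j$ over the sector. This proves the vanishing. It remains to see that $\psi^j$ has positive degree on a fiber.

Every subtree of positive degree must reach the contact point. The component which carries the interior marking is therefore not contracted and has a single pole. Choose a coordinate $z$ on it with the marking at $0$ and the pole at $\infty$. The map is
\[ b_0z^\theta+b_1z^{\theta+1}+\cdots+b_jz^{\theta+j}\neq0\,. \]
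The coefficients define a surjective morphism from the fiber to a weighted projective space of dimension $j$, and $\psi$ is the pullback of an ample class.
\end{proof}

\step{E}{The map $L'$ identifies the relative invariants of $(P,D)$ and $(\widehat P,D)$ in positive degree whose interior insertions are descendents of classes in $\BC1\oplus H_\exc$.}

\begin{proof}
Let $A$ be the product of the interior insertions. We use induction on the degree $d$, then on the genus $g$, and then on the number of factors of $A$. Let $\mathcal R$ be the finite-dimensional space of relative conditions $(e,\delta)$ with $e\leq d$. For $\rho\in\mathcal R$, set
\[ \Phi(\rho)=\sum_{b\geq1}\frac1{b!}\Big(\langle A\,|\,\rho^b\rangle^{P/D}_{g,d}-\langle L'A\,|\,\rho^b\rangle^{\widehat P/D}_{g,d}\Big)\,. \]
We must show that the polynomial $\Phi$ is zero.

Let $\mathbf s$ be a formal linear combination of descendents of classes in $I$. By Step D, the absolute invariants $\langle A\,e^{\mathbf s}\rangle_{g,d}$ of $P$ and $\widehat P$ agree. Degenerate both, with $\mathbf s$ specialized to $D_0$. The factors from $Z$ are the same in the two formulas. By induction, all terms cancel except those in which a single component on $P$ or $\widehat P$ carries the whole of $d$, $g$, and $A$. In these terms, each component on $Z$ has genus $0$, fiber class, and one contact point. Hence
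\[ \Phi(\rho(\mathbf s))=0\,, \]
where $\rho(\mathbf s)\in\mathcal R$ is the generating series of the latter components, with their gluing factors. By Lemma \ref{fiber}, the linear part of $\rho(\mathbf s)$ contains a triangular matrix with invertible diagonal blocks, and so is surjective. Therefore, $\Phi$ vanishes on a formal neighborhood of $\rho(0)$, and $\Phi=0$.
\end{proof}

\subsection{Identification of the isometry}
It remains to compute $L'$.

\step{F}{On $H_\exc$, we have $L'=L$.}

\begin{proof}
We apply Step E to discs with one primary insertion. Let $h\neq1$ have eigenvalue $\ee(\theta)$, with $\theta\leq\frac12$, on the line $l_+\subset V$. Consider discs of order $\theta$ at the point $l_+\in D$. Their counts define linear forms $\phi_h$ on $H_\exc$ and $\widehat\phi_h$ on $\widehat H_\exc$ with $\widehat\phi_h\circ L'=\phi_h$.

On $P$, the only such disc is the unobstructed map $z\mapsto z^\theta$ along $l_+$, with a marking of type $h$. So $\phi_h$ is a positive multiple of the form dual to $1_h$. We claim that $\widehat\phi_h\circ L$ is also a positive multiple of this form.

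\vspace{5pt}
\noindent$\bullet$ For the cyclic move, we differentiate \eqref{power} at $\eta=\xi$ and use the divisor equation. Only the first term survives. Together with the symmetric calculation at $[0:1:0:0]$, we find that $\widehat\phi_{h^j}$ is a positive multiple of
\[ -\sum_{i=1}^m\ee\Big(\frac{j(1-2i)}{2m}\Big)\,\ell_i\qquad(0<j<m)\,. \]
By \eqref{cycl}, these forms are dual to the vectors $L(1_{h^j})$.

\vspace{5pt}
\noindent$\bullet$ For the central move, the element $-1$ is covered by the case $m=2$. Let $\theta<\frac12$. The interior marking must have monodromy $\bar h$. The target is not expanded, since unmarked discs have order $\frac12$. The two projections to $\p(V)$ have total degree $2\theta$, and a nonconstant projection has degree at least $2\theta$. So there are exactly two discs, the unobstructed covers of the two rulings through $(l_+,l_+)$. Their markings have types $1_{\bar h,l_\pm}$, and their degrees on $E$ are $\pm2\theta$. Up to a positive factor,
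\[ \widehat\phi_h(1_{\bar h,l_\pm})=\ee(\pm\theta/2)\,, \]
and $\widehat\phi_h$ vanishes on the other symbols and on $E$. By \eqref{cen}, this form takes the value $1$ on $L(1_h)$ and the value $0$ on $L(1_{-h})$.

\vspace{5pt}
The claim follows, and so $L'(1_h)=\kappa_hL(1_h)$ with $\kappa_h>0$. The calculations for $h$ and $h^{-1}$ differ only by exchanging the eigenlines, so $\kappa_h=\kappa_{h^{-1}}$. As $L$ and $L'$ are both isometries, $\kappa_h\kappa_{h^{-1}}=1$. Hence $\kappa_h=1$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{adams}}

\subsection{Resolution}
The local comparison passes to the reduced theory by one more degeneration.

\begin{prop}\label{resolve}
For every $K3$ orbifold $\CX$ and every effective class $\beta\neq0$,
\[ \Big\langle\prod_i\tau_{a_i}(\gamma_i)\Big\rangle^{\CX}_{g,\beta}=\sum_{\pi_*\widetilde\beta=\beta}\ee(\xi\cdot\widetilde\beta)\,\Big\langle\prod_i\tau_{a_i}(L\gamma_i)\Big\rangle^{Y}_{g,\widetilde\beta}\,. \]
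\end{prop}
\begin{proof}
It suffices to prove the corresponding formula for the $K3$ orbifold $\CY$ obtained from $\CX$ by one move at a point $p$. The blow-up of $\CX\times\BA^1$ at $(p,0)$ degenerates $\CX$ to $\CX'\cup_DP$, where $\CX'=\mathrm{Bl}_p\CX$. Performing the move along the proper transform of $p\times\BA^1$ gives a degeneration of $\CY$ to $\CX'\cup_D\widetilde P$. The insertions restrict to the same classes on $\CX'$ in the two families. On $P$, they restrict to classes in $\BC1\oplus H_\exc$, and on $\widetilde P$ to the images of those classes under $L$. The class $\xi$ is supported on $\widetilde P$.

The symplectic form pulls back to a holomorphic $2$-form on both total spaces. As a logarithmic form, it vanishes on $P$, on $\widetilde P$, and on the bubbles of every expansion. It defines a cosection
\[ H^1(C,f^*T^{\log})\to H^1(C,\omega_C)=\BC \]
on the moduli spaces of maps to both families \cite{KL}. The cosection is surjective, because some component of $C$ maps nonconstantly to $X$. The reduced classes therefore specialize to the central fibers.

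The proof of the degeneration formula in \cite{AF} compares the obstruction theories along the gluing maps. On each glued moduli space, the cosection is pulled back from the $\CX'$ factor. The formula thus holds for reduced classes, with the reduced class on the (possibly disconnected) $\CX'$ factor and ordinary virtual classes on the other factors. Compare \cite{KL2,MPT}.

The $\CX'$ factors in the two formulas are identical. Since the curve is connected and $\beta\neq0$, every component on $P$ or $\widetilde P$ has positive degree. After summing over $\widetilde\beta$ with the weights $\ee(\xi\cdot\widetilde\beta)$, these components contribute the relative invariants of $(P,D)$ and $(\widehat P,D)$. They agree by Steps E and F.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Proposition \ref{K3} to each term of Proposition \ref{resolve}, and write $\widetilde\beta=k\alpha$. Since $L$ preserves degrees, we obtain the stated formula with the sum restricted to those $\alpha$ for which $k\alpha$ is effective. The restriction removes no nonzero term. Indeed, a lift $\alpha$ of $\beta/k$ is an algebraic class of positive degree on the pullback of an ample divisor of $X$. If $\alpha^2\geq-2$, then $\alpha$ is effective by Riemann-Roch. \qed

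\subsection{Proof of Theorem \ref{adams}}
By linearity, we may take the $\gamma_i$ to be rational. Since $\beta_k$ is primitive, Theorem \ref{main} for $\CX_k$ has a single outer term. Transporting it by $\varphi_k$ gives
\[
\Big\langle\prod_i\tau_{a_i}(\varphi_k\Psi_k^{-1}\gamma_i)\Big\rangle^{\CX_k}_{g,\beta_k}
=\sum_{\pi_*\alpha=\beta/k}\ee(\xi\cdot\alpha)\;\sP_{g,\alpha}\Big(\prod_i\tau_{a_i}(L\Psi_k^{-1}\gamma_i)\Big)\,.
\]
The left side is a rational number, so we may apply $\sigma_k$ to the right side. The weights become $\ee(k\,\xi\cdot\alpha)$. By Lemma \ref{galois}, the map $L\Psi_k^{-1}$ becomes $L$. The result is the inner sum for $k$ in Theorem \ref{main}. \qed

\section{An open problem}
Theorem \ref{main} is a numerical statement. For nonsingular surfaces, \cite[Conjecture 6]{OP} predicts the same formula for the Gromov-Witten classes in $H^*(\Mbar_{g,n})$. We expect Theorems \ref{main} and \ref{adams} to lift to $H^*(\Mbar_{g,n})$ with the same $\xi$, $L$, and $\Psi_k$, but we have not proven this. Neither the GW/PT correspondence of Section \ref{smooth} nor the dimension count of Lemma \ref{disc} controls pairings with non-tautological classes.

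\end{document}
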